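\documentclass[12pt]{amsart}

\usepackage{amssymb}

\newtheorem{prop}{Proposition}
\newtheorem{defin}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{corol}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\XX}{{\mathcal X}}
\newcommand{\GL}{{\rm GL}_2^+(\R)}
\newcommand{\per}{{\rm Per}}

\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\sig}{\sigma}
\newcommand{\Sig}{\Sigma}
\newcommand{\om}{\omega}
\newcommand{\bom}{\overline{\omega}}
\newcommand{\vp}{\varphi}
\newcommand{\pa}{\partial}

\begin{document}

\title[Periodic points of translation surfaces]
{Polynomial bounds for periodic points and blocked points
on translation surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

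\keywords{Translation surface, orbit closure, periodic point,
finite blocking, illumination, Picard--Fuchs relation}


\begin{abstract}
Eskin, Filip and Wright proved that a translation surface which does
not cover a torus has finitely many periodic points. We show that in
genus $g$ it has fewer than $32g^3$ of them, whatever its orbit
closure. If the orbit closure has no rel, our bound is linear in $g$,
which is the right order. As an application, a light source on such a
surface leaves fewer than $32g^3$ points dark.
\end{abstract}

\maketitle

\section*{Introduction and overview}

A {\em translation surface} is a compact Riemann surface $X$ with a
nonzero holomorphic one-form $\om$. We denote by $g$ its genus, by
$\Sig$ the set of zeros of $\om$, and by $n$ the number of zeros. The
group $\GL$ acts on translation surfaces, with or without marked
points. Its orbit closures are immersed submanifolds which are linear
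in period coordinates \cite{EM,EMM}.

Let $\MM$ be the orbit closure of $(X,\om)$. Marking a point
$y\in X\setminus\Sig$ usually raises the dimension of the orbit
closure by one. If the dimension does not change, $y$ is called {\em
periodic}. On a Veech surface these are the points with finite orbits
under the affine group. Periodic points are responsible for the
exceptional cases in the problems of illumination and finite blocking
\cite{AW}.

If $(X,\om)$ is a branched cover of a flat torus, its periodic points
are dense. Otherwise they form a finite set, by the work of Eskin,
Filip and Wright \cite{EFW}; see \cite{AW}. Their proof uses
equidistribution and gives no estimate. The problem treated here is to
bound this set explicitly, for an arbitrary orbit closure.

Our scheme is as follows. We deform $(X,\om)$ along its Teichm\"uller
disc. Every point $y$ then moves with constant velocity in flat
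coordinates. If $y$ is periodic, a theorem of Filip imposes a
Picard--Fuchs relation on certain abelian integrals with endpoint $y$.
The order of the relation may be large. However, since $y$ has no
acceleration, the relation is a polynomial equation in only two
unknowns, the position and the velocity. Differentiating it gives more
equations in the same unknowns. We show that they have no common
factor, and count their solutions by a resultant.

\medskip

Sections~\ref{equ} and~\ref{bound} involve no dynamics. In
section~\ref{equ} we attach a polynomial to an arbitrary
Picard--Fuchs relation and estimate the poles of its coefficients. In
section~\ref{bound} we count the points that satisfy the relation. The
main step is Proposition~\ref{unit_prop}, which excludes common
factors. The outcome is Theorem~\ref{count_thm}.

In section~\ref{rel} we find a single relation satisfied by all
periodic points. Its order depends on two standard invariants of
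$\MM$, the {\em rank} $r$ and the {\em rel} $\rho$. They satisfy
$\dim_{\C}\MM=2r+\rho$ and $0\le\rho\le n-1$. The order is
\begin{equation} \label{order_eq}
\ka(\MM)=2+\left\lfloor\frac{\rho}{\max(r-1,1)}\right\rfloor .
\end{equation}

Section~\ref{appli} contains the main results. Suppose that $(X,\om)$
is not a torus cover. Then it has at most
$$
2\,\ka(\MM)^2\,(2g-2+n)
$$
periodic points. See Theorem~\ref{main_thm}. This number is always
less than $32g^3$. It is at most $32(g-1)$ if $\rho=0$ or $\rho<r-1$,
and it is $O(g)$ whenever $\rho=O(r)$. See
Corollaries~\ref{cubic_cor} and~\ref{linear_cor}. Moreover, every
point of $X$ is finitely blocked from fewer than $32g^3$ points. This
bounds the number of dark points on $X$, and in any rational polygon
that unfolds to $X$. See Corollaries~\ref{block_cor}
and~\ref{bill_cor}.

The results on orbit closures that we quote are stated in the
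Appendix, section~\ref{app}.

\medskip

We now compare this with earlier work. For Veech surfaces the
finiteness of the set of periodic points is due to Gutkin, Hubert and
Schmidt \cite{GHS}. M\"oller \cite{Mo} identified these points with
torsion points on a factor of the Jacobian, which relates them to the
Manin--Mumford problem over function fields. The general estimates for
problems of that kind \cite{Bu,HP} grow at least exponentially with
the genus. For torsion points of the full Jacobian there is a
quadratic bound \cite{LSW}. Shinomiya \cite{Sh} estimated the number
of periodic points in terms of the topology of the surface and the
signature of its Veech group, and \cite{CEFL} gives an algorithm that
finds them.

Beyond Veech surfaces, periodic points have been classified for
particular orbit closures, notably for strata of abelian and of
quadratic differentials \cite{Ap,AW}. Baldi and Urbanik \cite{BU} gave
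an algorithmic approach to the finiteness theorem of \cite{EFW}. We
know of no polynomial bound in the literature that holds for all orbit
closures. The finiteness of the set of points left dark by a source is
a theorem of Leli\`evre, Monteil and Weiss \cite{LMW}; their proof
gives no estimate either.

Two of our tools are classical. Applying a Picard--Fuchs operator to
an abelian integral is Manin's idea \cite{Ma}. Counting solutions by
differentiating an equation and intersecting is the method of Buium
\cite{Bu} and of Hrushovski and Pillay \cite{HP}. In those works the
intersection takes place in a jet space whose dimension grows with the
data. Here it takes place on a surface, and this is why the bound is
polynomial.

\medskip

We expect that a linear bound holds for all orbit closures, but we do
not prove it when the rel is large compared with the rank. Our method
says nothing about dark points on torus covers.

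\section{Differential equations for marked points} \label{equ}

Throughout the paper $(X,\om)$ has genus $g\ge2$, and cohomology has
complex coefficients. Let $k_v$ be the order of the zero $v\in\Sig$.
Set
\begin{equation} \label{m_eq}
m=\sum_{v\in\Sig}(k_v+1)=2g-2+n.
\end{equation}

\subsection{The Teichm\"uller disc} \label{disc_sub}
Let $\Delta\subset\{|t|<1\}$ be a disc centered at zero. For
$t\in\Delta$ set
$$
\om_t=\om+t\,\bom.
$$
Let $(X_t,\om_t)$ be the corresponding translation surface. It is the
image of $(X,\om)$ under the real linear map $w\mapsto w+t\bar w$. The
surfaces $X_t$ are the fibers of a holomorphic family $\XX\to\Delta$.
As a topological space $\XX=X\times\Delta$, and $t\mapsto(y,t)$ is a
holomorphic section for every $y\in X$. For finite $S\subset X$ we
identify $H^1(X_t,S)$ with $H^1(X,S)$.

\begin{lem} \label{class_lem}
No holomorphic one-form on $X_t$ has the class $[\bom]\in H^1(X)$.
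\begin{proof}
The cup product of two holomorphic classes on $X_t$ vanishes, whereas
$[\om_t]\cup[\bom]=[\om]\cup[\bom]\ne0$.
\end{proof}
\end{lem}

A {\em chart} is a set $U=B\times\Delta$, where $B\subset X$ is a
small open disc, together with a path from a point of $\Sig$ to the
center of $B$. Continuing this path inside $B$, we obtain a path
$\ga_y$ from $\Sig$ to any $y\in B$. Set
$$
a(y)=\int_{\ga_y}\om,\qquad
z(y,t)=\int_{\ga_y}\om_t=a(y)+t\,\overline{a(y)}.
$$
The function $z$ is holomorphic on $U$, and $(z,t)$ are local
coordinates away from $\Sig\times\Delta$. The chart is {\em based at}
$v\in\Sig$ if $B$ is centered at $v$ and the path is constant. Such a
chart has coordinates $(\zeta,t)$ with $z=\zeta^{k_v+1}$.

By a {\em family of forms} $\eta$ we mean holomorphic one-forms
$\eta_t$ on $X_t$ which depend holomorphically on $t$. Its {\em
primitive} $F(y,t)=\int_{\ga_y}\eta_t$ is holomorphic on $U$. The
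class $[\eta_t]\in H^1(X,S)$ is holomorphic in $t$, for any finite
$S$.

Let $K(U)$ be the field of meromorphic functions on $U$. The partial
derivatives $\pa_z,\pa_t$ in the coordinates $(z,t)$ preserve $K(U)$.
We introduce a variable $b$, the velocity, and define a derivation of
the ring $K(U)[b]$ by
\begin{equation} \label{der_eq}
Df=\pa_tf+b\,\pa_zf\quad\mbox{for }f\in K(U),\qquad Db=0.
\end{equation}
It raises the degree in $b$ by at most one.

On a component of the overlap of two charts, the paths differ by a
fixed class $\ga\in H_1(X,\Sig;\Z)$. Denote the data of the second
chart by tildes. Then
\begin{equation} \label{change_eq}
\tilde z=z+\int_\ga\om_t,\qquad
\tilde F=F+\int_\ga\eta_t,\qquad
\tilde b=b+\int_\ga\bom,
\end{equation}
where the last formula is a definition. We have $Dt=1$,
$D\tilde z=\tilde b$ and $D\tilde b=0$. Hence $D$ does not depend on
the chart.

\begin{defin} \label{poly_def}
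A {\em polynomial on $\XX$} is a collection $P$ of elements of the
rings $K(U)[b]$, one for each chart, which agree on overlaps under
equation~\eqref{change_eq}. It is {\em admissible} if the following
conditions hold.

\noindent 1. Its coefficients are holomorphic away from
$\Sig\times\Delta$.

\noindent 2. In a chart based at a zero, $P$ is a polynomial in
$\be=b/z$ with holomorphic coefficients.
\end{defin}

The degree of $P$ in $b$ is the same in all charts, since $\XX$ is
connected.

\begin{lem} \label{adm_lem}
In a chart based at a zero, $D$ preserves the ring of polynomials in
$\be$ with holomorphic coefficients. In particular, if $P$ is
admissible, then so is $DP$.
\begin{proof}
Let $f$ be holomorphic. In the coordinates $(\zeta,t)$ we have
$$
Df=\pa_tf+\frac{\be\,\zeta\,\pa_\zeta f}{k_v+1},\qquad
D\be=-\be^2. \qedhere
$$
\end{proof}
\end{lem}

Let $y\in B\setminus\Sig$, and let $P\in K(U)[b]$ have coefficients
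holomorphic away from $\Sig\times\Delta$. Denote by $P[y](t)$ the
value of $P$ at the point $(y,t)$, with $b=\overline{a(y)}$. Since
$z(y,t)$ is affine in $t$ with slope $\overline{a(y)}$, the chain rule
gives
\begin{equation} \label{chain_eq}
(DP)[y]=\frac{d}{dt}\,P[y].
\end{equation}

\subsection{Relations and their polynomials} \label{relation_sub}

\begin{defin} \label{rel_def}
Let $\eta^1,\dots,\eta^s$ be families of forms such that
$\om_t,\eta^1_t,\dots,\eta^s_t$ are linearly independent for every
$t$. A {\em relation of order $\ka$} is an identity
\begin{equation} \label{rel_eq}
\sum_{i=1}^s\sum_{j=0}^{\ka}c_{ij}(t)\,\frac{d^j}{dt^j}[\eta^i_t]
=c(t)[\om_t]+c^*(t)[\bom]
\end{equation}
in $H^1(X,\Sig)$, where $c_{ij},c,c^*$ are holomorphic on $\Delta$ and
the $c_{ij}$ do not all vanish identically. A point
$y\in X\setminus\Sig$ is a {\em solution} of the relation if
equation~\eqref{rel_eq} holds in $H^1(X,\Sig\cup\{y\})$ for all
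$t\in\Delta$.
\end{defin}

Given a relation, let $F_i$ be the primitive of $\eta^i$ in a chart.
Set
\begin{equation} \label{R_eq}
R=\sum_{i,j}c_{ij}\,D^jF_i-c\,z-c^*\,b.
\end{equation}

\begin{prop} \label{R_prop}
Equation~\eqref{R_eq} defines an admissible polynomial on $\XX$. Its
degree $l$ satisfies $1\le l\le\ka$. If $y$ is a solution, then
$(D^jR)[y]=0$ for all $j\ge0$.
\begin{proof}
By equation~\eqref{change_eq}, the difference $\tilde R-R$ is the
difference of the two sides of equation~\eqref{rel_eq}, evaluated on
$\ga$. Hence $R$ is a polynomial on $\XX$. The functions $F_i$ and $z$
are holomorphic, and $b=z\be$ in a chart based at a zero. By
Lemma~\ref{adm_lem}, $R$ is admissible.

Let $y$ be a solution. By equation~\eqref{chain_eq}, $R[y]$ is the
difference of the two sides of equation~\eqref{rel_eq}, evaluated on
$\ga_y$. Thus $R[y]=0$. Differentiating in $t$, we get $(D^jR)[y]=0$.

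It remains to find the degree. Let $l$ be the largest index such that
some $c_{il}$ is not identically zero. Suppose that $l=0$. Then
$c^*(t)[\bom]$ is a holomorphic class on $X_t$, so $c^*=0$ by
Lemma~\ref{class_lem}. Now equation~\eqref{rel_eq} contradicts the
independence of the forms. Hence $l\ge1$.

The degree of $R$ is at most $l$. Choose $t$ with $c_{il}(t)\ne0$ for
some $i$, and set $\vp=\sum_ic_{il}(t)\eta^i_t/\om_t$. This is a
nonconstant meromorphic function on $X_t$, so it has a pole. On $X_t$
the coefficient of $b^l$ in $R$ is $\pa_z^{l-1}\vp$ if $l\ge2$, and
$\vp-c^*(t)$ if $l=1$. If a meromorphic function $\psi$ on $X_t$ has a
pole, then so does $\pa_z\psi=d\psi/\om_t$. Therefore this coefficient
is not zero.
\end{proof}
\end{prop}

\section{Bounds on the number of solutions} \label{bound}

\subsection{Absence of common factors} \label{unit_sub}
The roots of a common factor of the polynomials $D^jR$ would satisfy
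the Hopf equation $\pa_tb+b\,\pa_zb=0$. We will see that this prevents
them from having poles, while Lemma~\ref{class_lem} forces a pole.

\begin{prop} \label{unit_prop}
Let $R$ be a nonzero polynomial on $\XX$. Then in every chart $U$ the
elements $D^jR$, $j\ge0$, generate the unit ideal of $K(U)[b]$.
\begin{proof}
Let $H$ be the monic generator of this ideal. Greatest common divisors
do not change under extension of the coefficient field, and a
translation of $b$ takes monic polynomials to monic polynomials. Hence
the generators in different charts form a polynomial on $\XX$. Let $e$
be its degree, and suppose that $e\ge1$.

For $k\ge1$ let $p_k\in K(U)$ be the sum of the $k$-th powers of the
roots of $H$, counted with multiplicity. It is a polynomial in the
coefficients of $H$. We proceed in three steps.

\medskip

\noindent 1. {\em The equations for $p_k$.} The ideal is stable under
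$D$, so $H$ divides $DH$. On a suitable small open subset of $U$ we
have $H=\prod_i(b-b_i)^{\mu_i}$, where the $b_i(z,t)$ are distinct
holomorphic functions. There
$$
\frac{DH}{H}=-\sum_i\mu_i\,\frac{\pa_tb_i+b\,\pa_zb_i}{b-b_i}.
$$
The left hand side is a polynomial in $b$. Taking residues, we obtain
$\pa_tb_i+b_i\pa_zb_i=0$. We multiply this by $\mu_ib_i^{k-1}$ and sum
over $i$. The result is $\frac1k\pa_tp_k+\frac1{k+1}\pa_zp_{k+1}=0$,
or
\begin{equation} \label{power_eq}
\frac1k\,dp_k\wedge dz=\frac1{k+1}\,dp_{k+1}\wedge dt.
\end{equation}
This is an identity of meromorphic two-forms, so it holds on all of
$U$.

\medskip

\noindent 2. {\em The poles of $p_1$ lie in fibers of $\XX$.} Let $Z$
be the union of the polar sets of the coefficients of $H$ in $U$. Let
$C$ be an irreducible component of $Z$ on which $t$ is not constant.
We allow $C\subset\Sig\times\Delta$. Near a general point of $C$ there
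are coordinates $(\xi,t)$ in which $Z=C=\{\xi=0\}$. Let $\nu_k\ge0$ be
the order of the pole of $p_k$ along $C$.

Since $z$ is holomorphic, the left hand side of
equation~\eqref{power_eq} has a pole of order at most $\nu_k+1$. If
$\nu_{k+1}\ge1$, then
$dp_{k+1}\wedge dt=\pa_\xi p_{k+1}\,d\xi\wedge dt$ has a pole of order
exactly $\nu_{k+1}+1$. Thus $\nu_{k+1}\le\nu_k$, and so
$\nu_k\le\nu_1$ for all $k$.

Fix an integer $N>e\nu_1$. The $N$-th powers of the roots of $H$ are
the roots of a monic polynomial of degree $e$. By Newton's identities,
its coefficients are polynomials of degree at most $e$ in
$p_N,p_{2N},\dots,p_{eN}$. Hence these coefficients are
$O(|\xi|^{-e\nu_1})$ as $\xi\to0$, and so are its roots. Therefore the
roots of $H$ are $O(|\xi|^{-e\nu_1/N})$. It follows that
$p_1=o(|\xi|^{-1})$, that is, $\nu_1=0$.

\medskip

\noindent 3. {\em The contradiction.} Cover $\XX$ by finitely many
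charts. By step 2, the poles of the functions $p_1$ in these charts
lie in countably many fibers. Let $X_t$ be any other fiber. The
functions $p_1/e$ are holomorphic on their domains in $X_t$. By
equation~\eqref{change_eq}, on overlaps they satisfy
$$
\tilde p_1/e=p_1/e+\int_\ga\bom.
$$
Thus their differentials define a holomorphic one-form $\alpha$ on
$X_t$. The local primitives $\overline{a(y)}$ of $\bom$ obey the same
transition rule. Hence $[\alpha]=[\bom]$, contrary to
Lemma~\ref{class_lem}.
\end{proof}
\end{prop}

\subsection{Counting solutions} \label{count_sub}

\begin{thm} \label{count_thm}
A relation of order $\ka$ has at most $2\ka^2m$ solutions.
\begin{proof}
Let $R$ and $l$ be as in Proposition~\ref{R_prop}. Fix a chart $U$.
Let $h$ be an irreducible factor of $R$ in $K(U)[b]$, and write
$R=h^\mu R_0$ with $R_0$ prime to $h$. Then $1\le\mu\le l$. If $h$
divided $Dh$, it would divide every $D^jR$, contrary to
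Proposition~\ref{unit_prop}. Hence, by the Leibniz rule,
$$
D^\mu R\equiv\mu!\,(Dh)^\mu R_0\not\equiv0\pmod h.
$$
Thus the vectors $\lambda\in\C^l$ for which $h$ divides
$$
Q=\lambda_1DR+\dots+\lambda_lD^lR
$$
form a proper linear subspace. There are finitely many factors $h$, so
we can choose $\lambda$ such that $Q$ is prime to $R$ in $K(U)[b]$. By
Lemma~\ref{adm_lem}, $Q$ is an admissible polynomial on $\XX$ of
degree at most $2l$.

Let $W$ be the Sylvester resultant of $R$ and $Q$ with respect to $b$,
taken with the formal degrees $l$ and $2l$. Translations of $b$ do not
change the resultant. Hence $W$ is a meromorphic function on $\XX$,
holomorphic away from $\Sig\times\Delta$. It is not identically zero,
because $R$ has degree exactly $l$ and is prime to $Q$.

Consider a chart based at $v\in\Sig$. The substitution $b=z\be$
multiplies the resultant by $z^{2l^2}$. Since $R$ and $Q$ are
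admissible, $z^{2l^2}W$ is holomorphic in this chart. Thus $W$ has a
pole of order at most $2l^2(k_v+1)$ along $\{v\}\times\Delta$.

Choose $t$ such that $W$ does not vanish identically on $X_t$. By
equation~\eqref{m_eq}, the restriction of $W$ to $X_t$ has at most
$2l^2m$ poles, counted with multiplicity. Hence it has at most $2l^2m$
zeros. Let $y$ be a solution. By Proposition~\ref{R_prop}, the
polynomials $R$ and $Q$ have the common root $b=\overline{a(y)}$ at
the point $(y,t)$. Therefore $W(y,t)=0$. Since $l\le\ka$, the claim
follows.
\end{proof}
\end{thm}

\section{A relation satisfied by periodic points} \label{rel}

Let $\MM$ be the orbit closure of $(X,\om)$. Let
$T\subset H^1(X,\Sig)$ be its tangent space, and let $V$ be the image
of $T$ in $H^1(X)$. The rank and the rel are defined by
$$
\dim V=2r,\qquad\dim T=2r+\rho.
$$
Denote by $\per(X,\om)$ the set of periodic points. For
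$y\in\per(X,\om)$ let $T_y\subset H^1(X,\Sig\cup\{y\})$ be the tangent
space to the orbit closure of $(X,\om,y)$. Both $T$ and $T_y$ contain
$[\om]$ and $[\bom]$.

A field automorphism $\sig$ of $\C$ acts on cohomology through the
coefficients, and takes complex subspaces to complex subspaces of the
same dimension. By Lemma~\ref{forget_lem} in section~\ref{app}, the
natural map $H^1(X,\Sig\cup\{y\})\to H^1(X,\Sig)$ sends $T_y$
isomorphically onto $T$. This map is defined over $\Q$. Hence for
every $\sig$ it induces an isomorphism
\begin{equation} \label{iso_eq}
\sig T_y\longrightarrow\sig T.
\end{equation}
In particular, both spaces have the image $\sig V$ in $H^1(X)$.

\begin{prop} \label{rel_prop}
Suppose that $(X,\om)$ is not a torus cover. If $\Delta$ is small
enough, there is a relation of order $\ka(\MM)$ such that every
periodic point is a solution.
\begin{proof}
Set $\ka=\ka(\MM)$. The surfaces $(X_t,\om_t)$ lie in $\MM$, and for
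small $t$ the tangent space to $\MM$ at $(X_t,\om_t)$ is $T$. For an
automorphism $\sig$, let $E^\sig_t$ be the space of holomorphic forms
on $X_t$ with class in $\sig V$. It is the kernel of the natural map
$H^{1,0}(X_t)\to H^1(X)/\sig V$, which is holomorphic in $t$. By claim
2 of Theorem~\ref{hodge_thm}, $\dim E^\sig_t=r$. Hence the spaces
$E^\sig_t$ form a holomorphic vector bundle.

Let $\eta$ be a holomorphic section of this bundle. By claim 3 of
Theorem~\ref{hodge_thm}, the class of $\eta_t$ in $H^1(X,\Sig)$ lies
in $\sig T$. Let $y$ be periodic. The same claim, applied to the orbit
closure of $(X,\om,y)$, shows that the class of $\eta_t$ in
$H^1(X,\Sig\cup\{y\})$ lies in $\sig T_y$ for $t$ near zero. By
analyticity this holds for all $t\in\Delta$. The spaces $\sig T$ and
$\sig T_y$ do not depend on $t$, so they also contain all derivatives
of the respective classes. We now distinguish two cases.

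\medskip

\noindent 1. Let $r\ge2$. We take for $\sig$ the identity. After
shrinking $\Delta$, we complete $\om_t$ to a holomorphic frame
$\om_t,\eta^1_t,\dots,\eta^{r-1}_t$ of $E^\sig_t$. Consider the
$T$-valued functions
\begin{equation} \label{list_eq}
[\om_t],\qquad[\bom],\qquad
\frac{d^j}{dt^j}[\eta^i_t]\quad(1\le i\le r-1,\ 0\le j\le\ka).
\end{equation}
By equation~\eqref{order_eq}, $(r-1)(\ka-1)>\rho$. Hence the number of
these functions is
$$
2+(r-1)(\ka+1)>2r+\rho=\dim T.
$$
They are therefore linearly dependent over the field of meromorphic
germs at $t=0$. Clearing denominators and shrinking $\Delta$, we
obtain equation~\eqref{rel_eq}. The $c_{ij}$ are not all zero, because
$[\om_t]$ and $[\bom]$ are independent.

\medskip

\noindent 2. Let $r=1$, so that $V$ is spanned by $[\om]$ and
$[\bom]$. If $V$ were stable under all automorphisms of $\C$, it would
be defined over $\Q$. The absolute periods of $\om$ would then form a
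lattice, and $(X,\om)$ would be a torus cover. Hence, by claim 1 of
Theorem~\ref{hodge_thm}, there is $\sig$ with $\sig V\cap V=0$.

Let $\eta^1$ be a nowhere vanishing section of the line bundle
$E^\sig_t$. Then $\om_t$ and $\eta^1_t$ are independent. The $\sig
T$-valued functions $\frac{d^j}{dt^j}[\eta^1_t]$, $0\le j\le\ka$, are
$\ka+1=3+\rho$ in number, while $\dim\sig T=2+\rho$. As before, we
obtain equation~\eqref{rel_eq}, this time with $c=c^*=0$.

\medskip

In neither case does the relation depend on a periodic point. Let $y$
be periodic, and form the difference of the two sides of
equation~\eqref{rel_eq} in $H^1(X,\Sig\cup\{y\})$. It lies in
$\sig T_y$, and its image under the isomorphism~\eqref{iso_eq} is
zero. Hence it vanishes, and $y$ is a solution.
\end{proof}
\end{prop}

\section{Bounds on periodic points and blocked points} \label{appli}

\subsection{Periodic points} \label{per_sub}

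\begin{thm} \label{main_thm}
Let $(X,\om)$ be a translation surface of genus $g$ with $n$ zeros,
which is not a torus cover. Let $r$ and $\rho$ be the rank and the rel
of its orbit closure. Then
\begin{equation} \label{main_eq}
|\per(X,\om)|\le
2\left(2+\left\lfloor\frac{\rho}{\max(r-1,1)}\right\rfloor\right)^{2}
(2g-2+n).
\end{equation}
\begin{proof}
Apply Theorem~\ref{count_thm} to the relation of
Proposition~\ref{rel_prop}.
\end{proof}
\end{thm}

The proof does not use the finiteness theorem of \cite{EFW}.

\begin{corol} \label{cubic_cor}
A translation surface of genus $g$ which is not a torus cover has at
most $8(g-1)(2g-1)^2<32g^3$ periodic points.
\begin{proof}
The kernel of $H^1(X,\Sig)\to H^1(X)$ has dimension $n-1$, so
$\rho\le n-1$. Since $n\le2g-2$, we have $\ka(\MM)\le n+1\le2g-1$ and
$m\le4g-4$.
\end{proof}
\end{corol}

\begin{corol} \label{linear_cor}
Let the setting be as in Theorem~\ref{main_thm}. If $\rho=0$ or
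$\rho<r-1$, then $|\per(X,\om)|\le8(2g-2+n)\le32(g-1)$.
\begin{proof}
In both cases $\ka(\MM)=2$.
\end{proof}
\end{corol}

\begin{rem} \label{sharp_rem}
{\em The order of growth in Corollary~\ref{linear_cor} cannot be
improved. Let $(X,\om)$ be a generic surface in the hyperelliptic
component of the stratum with a single zero. Then $\rho=0$, and our
bound is $16g-8$. The $2g+1$ Weierstrass points other than the zero
are periodic.}
\end{rem}

\subsection{Finite blocking and illumination on surfaces}
\label{block_sub}
By a {\em segment} we mean a straight segment on $X$ with no zeros in
its interior. Points $x,y\in X$ are {\em finitely blocked} if some
finite subset of $X\setminus\{x,y\}$ meets every segment from $x$ to
$y$. The point $y$ is {\em dark} for the source $x$ if there is no
such segment. A dark point is finitely blocked from the source.

\begin{corol} \label{block_cor}
Let $(X,\om)$ be a translation surface of genus $g$ which is not a
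torus cover, and let $x\in X$ be arbitrary. Then $x$ is finitely
blocked from at most
$$
\left(2\ka(\MM)^2+1\right)(2g-2+n)<32g^3
$$
points. The same bound holds for the number of dark points.
\begin{proof}
We use Theorem~\ref{aw_thm}. The surface $X'$ in that theorem has
genus at least two. By the Riemann--Hurwitz formula, the covering
$X\to X'$ has degree at most $g-1$. Hence the fibers of $\pi$ have at
most $2g-2$ points. A point finitely blocked from $x$ is periodic, or
is a zero, or lies in the fiber through $x$. By
Theorem~\ref{main_thm}, there are at most $2\ka(\MM)^2m+n+2g-2$ such
points. Finally, $(2(2g-1)^2+1)(4g-4)<32g^3$.
\end{proof}
\end{corol}

\subsection{Illumination in rational polygons} \label{bill_sub}
Let $P$ be a rational polygon. A billiard orbit stops when it reaches
a corner. A point of $P$ is dark for a source if no billiard orbit
from the source reaches it. We take the source and the target distinct
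from the corners.

\begin{corol} \label{bill_cor}
Suppose that the unfolding of $P$ has genus $g$ and is not a torus
cover. Then every source in $P$ leaves fewer than $32g^3$ points dark.
\begin{proof}
Let $(X,\om)$ be the unfolding, and fix a lift $x\in X$ of the source.
Let $y\in X$ be a lift of a dark point. A segment from $x$ to $y$ that
avoided the lifts of the corners would project to a billiard orbit.
Hence these finitely many lifts block $x$ from $y$, and
Corollary~\ref{block_cor} applies.
\end{proof}
\end{corol}

\section{Appendix: Orbit closures and marked points} \label{app}

Let $S\subset X$ consist of the zeros of $\om$ and of the marked
point, if there is one. The class $[\om]\in H^1(X,S)$ gives the {\em
period coordinates} on the stratum.

By the theorems of Eskin, Mirzakhani and Mohammadi \cite{EM,EMM}, an
orbit closure is the image of a connected manifold under a proper
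immersion. In period coordinates each of its local branches is an open
subset of a complex linear subspace defined over $\R$. We call this
subspace the tangent space. The points lying on several branches form
a proper closed invariant subset. Hence there is a single branch at
any point whose orbit is dense in the orbit closure. These are the
only points that we use.

\begin{thm} \label{hodge_thm}
Let $T\subset H^1(X,S)$ be the tangent space to an orbit closure at a
point $(X,\om)$, and let $V$ be the image of $T$ in $H^1(X)$. Let
$\sig$ be a field automorphism of $\C$. Then the following claims
hold.

\noindent 1. The space $V$ has even dimension $2r$. Either $\sig V=V$
or $\sig V\cap V=0$.

\noindent 2. The holomorphic one-forms on $X$ whose classes lie in
$\sig V$ form a space of dimension $r$.

\noindent 3. If $\eta$ is such a form, then its class in $H^1(X,S)$
lies in $\sig T$.
\end{thm}

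In claim 1, the space $V$ is symplectic by \cite{AEM}. By Wright's
theorem \cite{Wr}, $T$ is defined over a number field, and the Galois
conjugates of $V$ form a direct sum. Claim 2 is Filip's theorem that
these conjugates are real Hodge substructures \cite{Fi1}. Claim 3 is
his splitting theorem \cite{Fi2}: the lift of $\sig V$ to relative
cohomology determined by $\sig T$ is compatible with the Hodge
filtration. For Teichm\"uller curves claims 2 and 3 go back to
M\"oller; see \cite{Mo}.

\begin{rem} \label{marked_rem}
{\em The case with a marked point $y$ follows from the case without
one. Pass to a double cover branched over $y$ and over a zero. All
preimages of points of $S$ are then zeros. The pull-back of relative
cohomology is injective and defined over $\Q$, and it identifies the
tangent spaces to the two orbit closures. A holomorphic form on the
cover whose class is a pull-back is itself a pull-back.}
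\end{rem}

The next fact is standard; compare \cite{AW}. We use the notation of
section~\ref{rel}.

\begin{lem} \label{forget_lem}
Let $y$ be a periodic point. Then the natural map
$H^1(X,\Sig\cup\{y\})\to H^1(X,\Sig)$ sends $T_y$ isomorphically onto
$T$.
\begin{proof}
Let $\MM_y$ be the orbit closure of $(X,\om,y)$, and let $f$ be the
map of strata that forgets the marked point. The map in question is
$f$, written in period coordinates. Since $f(\MM_y)\subset\MM$, it
sends $T_y$ into $T$. These spaces have the same dimension, so it
suffices to prove injectivity.

The kernel of $H^1(X,\Sig\cup\{y\})\to H^1(X,\Sig)$ is the line
tangent to the fiber of $f$. Suppose that $T_y$ contains this line.
Both are locally constant in period coordinates, so the inclusion
holds on every branch at every point of $\MM_y$. Then $\MM_y$ meets
each fiber of $f$ in an open and closed set. The fibers are connected,
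hence $\MM_y$ is a union of fibers. Since $f$ is open and surjective,
$f(\MM_y)$ is closed. It is invariant and contains $(X,\om)$, so it
equals $\MM$. Thus $\dim\MM_y=\dim\MM+1$, and $y$ is not periodic.
\end{proof}
\end{lem}

The last result is due to Apisa and Wright \cite{AW}. It is used only
in sections~\ref{block_sub} and~\ref{bill_sub}.

\begin{thm} \label{aw_thm}
Suppose that $(X,\om)$ is not a torus cover. Then there are a
translation covering $X\to X'$, possibly branched, and a map of degree
at most two from $X'$ onto a half-translation surface, whose
composition $\pi$ has the following property. If $x,y\in X$ are
finitely blocked, then either both belong to $\Sig\cup\per(X,\om)$, or
$\pi(x)=\pi(y)$.
\end{thm}

\begin{thebibliography}{99}

\bibitem{Ap} P. Apisa, {\em ${\rm GL}_2\R$-invariant measures in
marked strata: generic marked points, Earle--Kra for strata, and
illumination}, Geom. Topol. {\bf 24} (2020), 373--408.

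\bibitem{AW} P. Apisa and A. Wright, {\em Marked points on translation
surfaces}, Geom. Topol. {\bf 25} (2021), 2913--2961.

\bibitem{AEM} A. Avila, A. Eskin and M. M\"oller, {\em Symplectic and
isometric ${\rm SL}(2,\R)$-invariant subbundles of the Hodge bundle},
J. Reine Angew. Math. {\bf 732} (2017), 1--20.

\bibitem{BU} G. Baldi and D. Urbanik, {\em Effective atypical
intersections and applications to orbit closures}, preprint, 2024.

\bibitem{Bu} A. Buium, {\em Effective bound for the geometric Lang
conjecture}, Duke Math. J. {\bf 71} (1993), 475--499.

\bibitem{CEFL} Z. Chowdhury, S. Everett, S. Freedman and D. Lee, {\em
Computing periodic points on Veech surfaces}, Geom. Dedicata {\bf 217}
(2023).

\bibitem{EFW} A. Eskin, S. Filip and A. Wright, {\em The algebraic
hull of the Kontsevich--Zorich cocycle}, Ann. of Math. {\bf 188}
(2018), 281--313.

\bibitem{EM} A. Eskin and M. Mirzakhani, {\em Invariant and stationary
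measures for the ${\rm SL}(2,\R)$ action on moduli space}, Publ. Math.
IH\'ES {\bf 127} (2018), 95--324.

\bibitem{EMM} A. Eskin, M. Mirzakhani and A. Mohammadi, {\em
Isolation, equidistribution, and orbit closures for the
${\rm SL}(2,\R)$ action on moduli space}, Ann. of Math. {\bf 182}
(2015), 673--721.

\bibitem{Fi1} S. Filip, {\em Semisimplicity and rigidity of the
Kontsevich--Zorich cocycle}, Invent. Math. {\bf 205} (2016), 617--670.

\bibitem{Fi2} S. Filip, {\em Splitting mixed Hodge structures over
affine invariant manifolds}, Ann. of Math. {\bf 183} (2016), 681--713.

\bibitem{GHS} E. Gutkin, P. Hubert and T. Schmidt, {\em Affine
diffeomorphisms of translation surfaces: periodic points, Fuchsian
groups, and arithmeticity}, Ann. Sci. \'Ecole Norm. Sup. {\bf 36}
(2003), 847--866.

\bibitem{HP} E. Hrushovski and A. Pillay, {\em Effective bounds for
the number of transcendental points on subvarieties of semi-abelian
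varieties}, Amer. J. Math. {\bf 122} (2000), 439--450.

\bibitem{LMW} S. Leli\`evre, T. Monteil and B. Weiss, {\em Everything
is illuminated}, Geom. Topol. {\bf 20} (2016), 1737--1762.

\bibitem{LSW} N. Looper, J. Silverman and R. Wilms, {\em A uniform
quantitative Manin--Mumford theorem for curves over function fields},
preprint, 2021.

\bibitem{Ma} Yu. Manin, {\em Rational points of algebraic curves over
function fields}, Izv. Akad. Nauk SSSR Ser. Mat. {\bf 27} (1963),
1395--1440.

\bibitem{Mo} M. M\"oller, {\em Periodic points on Veech surfaces and
the Mordell--Weil group over a Teichm\"uller curve}, Invent. Math.
{\bf 165} (2006), 633--649.

\bibitem{Sh} Y. Shinomiya, {\em Veech surfaces and their periodic
points}, Conform. Geom. Dyn. {\bf 20} (2016), 176--196.

\bibitem{Wr} A. Wright, {\em The field of definition of affine
invariant submanifolds of the moduli space of abelian differentials},
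Geom. Topol. {\bf 18} (2014), 1323--1341.

\end{thebibliography}

\end{document}
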